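\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{statement}{statement}[section]
\newtheorem{corollary}[statement]{Corollary}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{remark}[statement]{Remark}
\newtheorem{theorem}[statement]{Theorem}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\vspace{-2cm}\textbf{Derivatives of Tutte Polynomials\\ and Correlation Inequalities}\\[4pt]
{\large\bf Forests, Bases, and the Constant 4/3}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two edges $e,f$ of a random forest of any weighted graph satisfy
$\PP(e,f)\le\frac43\PP(e)\PP(f)$, and that their covariance is at most, in absolute value,
the probability that they are connected by the forest.
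Both results come from a Lee--Yang theorem for forests, with a symmetric matrix as variable.
For general matroids, a formula in terms of derivatives of the Tutte polynomial shows that no constant
smaller than $4/3$ is possible. This disproves the conjecture of Br\"and\'en and Huh that $8/7$ always suffices.
\end{abstract}

\noindent
AMS Classification: Primary: 05B35. Secondary: 05C31, 60C05, 82B20.

\medskip\noindent
Keywords: matroid, Tutte polynomial derivative, internal activity, external activity, corank, nullity,
random forest, negative correlation, Rayleigh inequality, stable polynomial, correlation constant

\section*{Introduction}

Let $M$ be a matroid on a set $E$. Write $cr(A)=r(M)-r(A)$ and $nl(A)=|A|-r(A)$ for the corank and the nullity of $A\subseteq E$.
The Tutte polynomial of $M$ is
\begin{equation}\label{eq:tutte}
t(M;x,y)=\sum_{A\subseteq E}(x-1)^{cr(A)}(y-1)^{nl(A)}.
\end{equation}
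M. Las Vergnas \cite{LV13} proved that $\frac1{p!q!}\,\partial^{p+q}t/\partial x^p\partial y^q$ enumerates by activities the subsets of corank $p$ and nullity $q$.
At the point $(1,1)$, if $t_{pq}$ denotes the number of these subsets, his theorem gives
\begin{equation}\label{eq:tpq}
t_{pq}=\frac1{p!q!}\frac{\partial^{p+q}t}{\partial x^p\partial y^q}(M;1,1)
=\sum_{B\ \mathrm{basis}}\binom{\iota(B)}p\binom{\epsilon(B)}q ,
\end{equation}
where $\iota$ and $\epsilon$ are the internal and external activities.

For $x,y\ge1$, the terms of (\ref{eq:tutte}) are proportional to the probabilities of a random subset of $E$.
This subset is a random basis at $(1,1)$, and a random independent set at $(2,1)$.
The present paper deals with the correlation of two of its elements.

\medskip
Two edges of a random spanning tree are negatively correlated, by Kirchhoff's theory of electrical networks.
The same was conjectured for a random forest by J. Kahn \cite{Ka00} and P. Winkler; see \cite{Pe00}\cite{GW04}.
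The conjecture is known for small graphs \cite{GW04} and for series-parallel graphs \cite{SW08}\cite{Wa08}.
With equal weights, it has recently been established for complete graphs \cite{Gu26}\cite{CR26} and complete bipartite graphs \cite{CF26}.

For arbitrary graphs, the best uniform estimate known to us is
$$\PP(e,f)\le2\,\PP(e)\PP(f).$$
It is due to J. Huh, B. Schr\"oter and B. Wang \cite{HSW22}, and to P. Br\"and\'en and J. Huh \cite{BH20}, and it holds in every matroid.
Bounds depending on the weights of $e$ and $f$ have been given by P. Tang and Z. Zhang \cite{TZ26}.

In general matroids, positive correlation does occur, as observed by P.D. Seymour and D.J.A. Welsh \cite{SW75}.
For random bases, the examples of \cite{HSW22} show that the constant $2$ cannot be replaced by less than $8/7$.
It is conjectured in \cite{BH20} that $8/7$ is valid for the bases of every matroid.

\medskip
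We prove that the constant $4/3$ is valid for the forests of every weighted graph, as the first case of an inequality for any number of edges.
We also bound the covariance of two edges from both sides by a connection probability.
Then we show that no constant below $4/3$ is valid for general matroids, so that the conjecture of \cite{BH20} fails.
Section 1 contains the statements.

The results on forests are proved in Section 2, from a theorem on the zeros of a determinantal extension of the forest polynomial.
The edge operator used there is a commutative form of the fermionic representation of forests of S. Caracciolo, J.L. Jacobsen, H. Saleur, A.D. Sokal and A. Sportiello \cite{CJSSS04}; see also \cite{BCHS21}.
The new observation is that this operator preserves stability.

In Section 3, we express the correlation of two suitable elements by the derivatives (\ref{eq:tpq}).
The resulting examples are in the spirit of those of \cite{HSW22}, with uniform matroids of large rank as building blocks.

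\medskip
We point out two things that are not proved here.
The conjecture of Kahn and Winkler asks for the constant $1$, and we do not reach it.
For general matroids, we only place the best constant between $4/3$ and $2$.

\section*{Correlation Ratios}

We recall here the definitions and the two known results used in the sequel.

Let $X$ be a random subset of $E$, and $e,f$ be distinct elements.
For $i,j\in\{0,1\}$, let $P_{ij}$ be the probability that $|X\cap\{e\}|=i$ and $|X\cap\{f\}|=j$.
Then
$$\Cov(e,f):=\PP(e,f\in X)-\PP(e\in X)\PP(f\in X)=P_{11}P_{00}-P_{10}P_{01}.$$
When $P_{10}P_{01}\ne0$, the {\it correlation ratio} of $e$ and $f$ is
$$\rho(e,f)=\frac{P_{11}P_{00}}{P_{10}P_{01}}.$$

Given positive weights $w_g$, $g\in E$, set $w^A=\prod_{g\in A}w_g$.
A {\it random basis} of a matroid, resp. a {\it random forest} of a graph, is a basis resp. an acyclic set of edges $A$ chosen with probability proportional to $w^A$.

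The ratio $\rho(e,f)$ does not depend on $w_e$ and $w_f$.
If $P_{00}\neq0$, it is the limit of $\PP(e,f\in X)/\PP(e\in X)\PP(f\in X)$ when $w_e,w_f\to0$.
It follows easily that, for $c\ge1$, the inequality
$$\PP(e,f\in X)\le c\,\PP(e\in X)\PP(f\in X)$$
holds for all values of $w_e,w_f$ if and only if $\rho(e,f)\le c$.
In the terminology of \cite{BH20}, a matroid having a pair with $\rho(e,f)>c$ for its bases is not {\it $c$-Rayleigh}.

\medskip
By \cite{HSW22}, for a random basis of any matroid we have $\rho(e,f)\le2$.
The supremum of $\rho(e,f)$ over the weighted matroids representable over a field is the {\it correlation constant} of that field.
By \cite{HSW22} again, it is at least $8/7$.

\section{Correlations in Forests and in Matroids}

This section presents the main results, with examples. The proofs are given in Sections 2 and 3.

\medskip
Let $G=(V,E)$ be a finite graph with positive edge weights, and $F$ be a random forest of $G$.
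The {\it trees} of $F$ are the components of $(V,F)$, isolated vertices included.
For a tree $K$ and $J\subseteq E$, we denote by $|J\cap K|$ the number of edges of $K$ which belong to $J$.

\begin{theorem}\label{thm:forests}
For every set $J$ of $k$ edges, we have
$$\EE\Bigl[\mathbf 1_{J\subseteq F}\prod_{K\ \mathrm{tree\ of}\ F}\bigl(1+|J\cap K|\bigr)\Bigr]
\le2^k\prod_{e\in J}\PP(e\in F).$$
In particular,
$$\PP(J\subseteq F)\le\frac{2^k}{k+1}\prod_{e\in J}\PP(e\in F),$$
and
$$\PP(\text{the edges of $J$ lie in $k$ different trees of $F$})\le\prod_{e\in J}\PP(e\in F).$$
\end{theorem}

The last inequality is the conjectured one, with the constant $1$, for edges lying in different trees.
For $k=2$, Theorem \ref{thm:forests} gives the following.

\begin{corollary}\label{cor:43}
For distinct edges $e,f$ of any weighted graph, we have
$$\PP(e,f\in F)\le\tfrac43\,\PP(e\in F)\,\PP(f\in F).$$
\end{corollary}

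The covariance can also be estimated from both sides. Consider the events

\smallskip
$\mathcal C_1$: $e\in F$, $f\in F$, and $e,f$ lie in the same tree,

$\mathcal C_0$: $e\in F$, $f\notin F$, and both ends of $f$ lie in the tree containing $e$.

\begin{theorem}\label{thm:twosided}
For distinct edges $e,f$ of any weighted graph, we have
$$-\PP(\mathcal C_0)-\tfrac14\PP(\mathcal C_1)\le\Cov(e,f)\le\tfrac14\PP(\mathcal C_1).$$
In particular, $|\Cov(e,f)|$ is at most the probability that some tree of $F$ contains $e$ and both ends of $f$.
\end{theorem}

The coefficient of $\PP(\mathcal C_0)$ cannot be improved: take two parallel edges, and let $w_f\to\infty$.

By Theorem \ref{thm:twosided}, any bound on connection probabilities is also a bound on edge covariances, in every graph and for all weights.
This applies for instance to the polynomial decay of connection probabilities in $\mathbb Z^2$ established in \cite{BCHS21}.

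\medskip\noindent
{\bf Example 1}

\smallskip
Let $G=K_4$ with unit weights, and $e,f$ be two disjoint edges.
There are $38$ forests. Among them, $14$ contain $e$, and $5$ contain both $e$ and $f$.
In $4$ of these $5$ forests the two edges lie in the same tree.
Theorem \ref{thm:forests} reads $(4\cdot1+3\cdot4)/38\le4\,(14/38)^2$, that is $608\le784$.
We have $\Cov(e,f)=-6/38^2$ and $\PP(\mathcal C_0)=\PP(\mathcal C_1)=4/38$.

\bigskip
We now turn to general matroids.
Let $N$ be a matroid on $E$.
We denote by $N^+$ the matroid on $E\cup\{e,f\}$ obtained from $N$ by a free coextension by $e$, followed by a free extension by $f$.
Thus $N^+/e\setminus f=N$, and we have a matroid perspective $N^+\setminus\{e,f\}\to N\to N^+/\{e,f\}$.

\begin{theorem}\label{thm:ratio}
For a uniform random basis of $N^+$, we have
$$\rho(e,f)=\frac{t_{10}\,t_{01}}{t_{00}\,(t_{00}+t_{11})}
=\frac{\EE\,\iota\cdot\EE\,\epsilon}{1+\EE(\iota\epsilon)},$$
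where the $t_{pq}$ are the derivatives (\ref{eq:tpq}) of the Tutte polynomial of $N$,
and $\iota,\epsilon$ are the activities of a uniform random basis of $N$.
\end{theorem}

\begin{corollary}\label{cor:87}
Let $s\ge1$ and $N=U_{s,2s}\oplus U_{s,2s}$. In $N^+$ we have
$$\rho(e,f)=\frac{4s^2}{3s^2+2s+1}.$$
Hence, for every $c<4/3$ there is a matroid which is not $c$-Rayleigh,
and the correlation constant of every infinite field is at least $4/3$.
\end{corollary}

\noindent
{\bf Example 2}

\smallskip
For $s=5$, the matroid $N^+$ has $22$ elements and rank $11$. Its bases are counted in Table 1.
We get $\rho(e,f)=50/43>8/7$.

$$
\begin{array}{|l||l|l|r|}
\hline
\text{bases of }N^+&\text{number}&\text{for }s=5&\\ \hline\hline
\text{containing $e$ and $f$}&t_{10}&2\cdot252\cdot210&105840\\ \hline
\text{containing neither}&t_{01}&2\cdot252\cdot210&105840\\ \hline
\text{containing $e$ only}&t_{00}&252^2&63504\\ \hline
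\text{containing $f$ only}&t_{00}+t_{11}&252^2+2\cdot210^2&151704\\ \hline
\end{array}
$$
\centerline{Table 1}

\medskip
If all weights are equal and large, a random independent set is a basis with probability close to $1$.
Therefore, by Corollary \ref{cor:87}, no constant smaller than that of Corollary \ref{cor:43} can hold for the independent sets of all matroids.

The same construction produces positive correlation at every point below the hyperbola $(x-1)(y-1)=1$.

\begin{theorem}\label{thm:allq}
Let $x,y\ge1$, and suppose that $q=(x-1)(y-1)<1$.
Let $N$ be the direct sum of $k$ copies of $U_{1,2}$, with $k>2(x+y)/(1-q)$.
Choose a subset $X$ of the elements of $N^+$ with probability proportional to $(x-1)^{cr(X)}(y-1)^{nl(X)}$.
Then $\Cov(e,f)>0$.
\end{theorem}

Thus there is no $q<1$ at which the Potts--Rayleigh inequality of \cite{Wa08} holds for all matroids.

\section{A Lee--Yang Theorem for Forests}

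Loops belong to no forest, so we assume that $G$ has none.

Let $F$ be a forest. For $u\in\mathbb R^V$, let $u^F$ be the vector indexed by the trees of $F$ defined by $u^F_K=\sum_{a\in K}u_a$.
Similarly, for a complex symmetric $V\times V$ matrix $S$, let $S^F$ be the matrix indexed by the trees of $F$ defined by
$$S^F_{KK'}=\sum_{a\in K,\ b\in K'}S_{ab}.$$
We have $(uu^T)^F=u^F(u^F)^T$. Set
$$\Psi_G(S)=\sum_{F\ \mathrm{forest\ of}\ G}w^F\det(I+S^F).$$
Then $Z=\Psi_G(0)$ is the generating function of forests.
Note that $\Psi_G(S+s\,uu^T)$ is an affine function of $s$, since $s$ enters each determinant through a matrix of rank at most one.

The main result of this section is the following.

\begin{theorem}\label{thm:leeyang}
If the imaginary part of $S$ is positive definite, then $\Psi_G(S)\ne0$.
\end{theorem}

The proof uses two lemmas. We write $\partial_a$ for $\partial/\partial S_{aa}$, and $\mathbf 1_a$ for the unit vector of the vertex $a$.

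\begin{lemma}\label{lem:edge}
Let $e=ab$ be an edge of $G$, and $u=\mathbf 1_a-\mathbf 1_b$. Then
$$\Psi_G(S)=\bigl[(1-w_e\,\partial_a\partial_b)\Psi_{G\setminus e}\bigr](S+w_e\,uu^T).$$
\end{lemma}

\begin{proof}
Set $\varphi_F(S)=\det(I+S^F)$. For a forest $F$ of $G\setminus e$, we compute
$$\Theta_F=\bigl[(1-w_e\,\partial_a\partial_b)\varphi_F\bigr](S+w_e\,uu^T).$$

Suppose that $a$ and $b$ are in the same tree of $F$. Then $u^F=0$.
The variables $S_{aa}$ and $S_{bb}$ occur only in one and the same entry of $S^F$, hence $\partial_a\partial_b\varphi_F=0$.
We get $\Theta_F=\varphi_F(S)$.

Suppose that $a\in K$ and $b\in K'$, with $K\ne K'$.
Set $R=I+S^F$, and let $R_0$ be obtained from $R$ by deleting the rows and columns $K$ and $K'$.
We have $\partial_a\partial_b\varphi_F=\det R_0$, and this minor is not changed by adding $w_euu^T$ to $S$.

In the matrix $R+w_eu^F(u^F)^T$, add row $K'$ to row $K$, and column $K'$ to column $K$.
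Then $w_e$ occurs only in the diagonal entry $K'$. It follows that
$$\varphi_F(S+w_euu^T)=\det R+w_e\det R_1,$$
where $R_1$ is obtained from $R$ by the same two additions, followed by the deletion of row and column $K'$.
The matrix $R_1$ is equal to $I+S^{F\cup\{e\}}$, except that its diagonal entry for the tree containing $e$ is greater by $1$.
Hence $\det R_1=\varphi_{F\cup\{e\}}(S)+\det R_0$, and
$$\Theta_F=\varphi_F(S)+w_e\,\varphi_{F\cup\{e\}}(S).$$

The lemma follows by multiplying by $w^F$ and summing over $F$.
\end{proof}

The second lemma is classical in the theory of stable polynomials \cite{HL72}\cite{LS81}\cite{BB09}. We include its short proof.

\begin{lemma}\label{lem:HL}
Let $P(z,z')=\alpha+\beta z+\gamma z'+\delta zz'$ be a complex polynomial having no zero with $\im z\ge0$ and $\im z'\ge0$.
Then $\alpha-w\delta\ne0$ for every $w>0$.
\end{lemma}

\begin{proof}
Suppose $\alpha=w\delta$. Since $\alpha=P(0,0)\ne0$, we have $\delta\ne0$.

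If $\beta\gamma\ne0$, choose $z$ with $z^2=w\gamma/\beta$ and $\im z\ge0$, and set $z'=-w/z$.
If $\beta=0$, choose $z$ with $\im z\ge0$ and $\im(z+\gamma/\delta)>0$, and set $z'=-w/(z+\gamma/\delta)$.
In both cases $\im z'\ge0$ and $P(z,z')=0$, a contradiction.
The case $\gamma=0$ is symmetric to the case $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leeyang}]
We use induction on the number of edges.
If there is none, then $\Psi_G(S)=\det(I+S)$.
For a complex vector $v\ne0$, the number $v^*(I+S)v$ has imaginary part $v^*(\im S)v>0$. Hence $I+S$ is invertible.

Otherwise, let $e=ab$ and $u$ be as in Lemma \ref{lem:edge}. The matrix $S'=S+w_euu^T$ has the same imaginary part as $S$. Set
$$P(z,z')=\Psi_{G\setminus e}(S'+z\mathbf 1_a\mathbf 1_a^T+z'\mathbf 1_b\mathbf 1_b^T).$$
This polynomial is affine in each variable. By induction, it has no zero with $\im z\ge0$ and $\im z'\ge0$.
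In the notation of Lemma \ref{lem:HL}, Lemma \ref{lem:edge} says that $\Psi_G(S)=\alpha-w_e\delta$. Hence $\Psi_G(S)\ne0$.
\end{proof}

Real inequalities follow from Theorem \ref{thm:leeyang} by a standard argument; compare \cite{Br07}.

\begin{proposition}\label{prop:rayleigh}
Let $S_0$ be a real symmetric matrix, and $u,v\in\mathbb R^V$. Write
$$\Psi_G(S_0+s\,uu^T+s'\,vv^T)=\alpha+\beta s+\gamma s'+\delta ss'.$$
Then $\alpha\delta\le\beta\gamma$.
\end{proposition}

\begin{proof}
Suppose $\alpha\delta>\beta\gamma$. Then $\gamma+\delta i\ne0$.
For $s=i$, the polynomial vanishes at $s'=-(\alpha+\beta i)/(\gamma+\delta i)$, whose imaginary part is $(\alpha\delta-\beta\gamma)/(\gamma^2+\delta^2)>0$.

Replace $S_0$ by $S_0+i\eta I$, with $\eta>0$ small.
The four coefficients depend continuously on $\eta$, hence for $s=i$ there is still a root $s'$ with $\im s'>0$.
We have found a zero of $\Psi_G$ with positive definite imaginary part, contradicting Theorem \ref{thm:leeyang}.
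\end{proof}

For $u_1,\dots,u_k\in\mathbb R^V$, let $\Gamma(u_1,\dots,u_k)$ be the Gram determinant of the vectors $u_1^F,\dots,u_k^F$.
It is a nonnegative function of the random forest $F$.
By the identity $\det(I+UDU^T)=\det(I+DU^TU)$ and the expansion in principal minors, we have
\begin{equation}\label{eq:gram}
\frac1Z\,\Psi_G\Bigl(\sum_{i=1}^ks_i\,u_iu_i^T\Bigr)
=\sum_{L\subseteq\{1,\dots,k\}}\EE\,\Gamma(u_i:i\in L)\prod_{i\in L}s_i .
\end{equation}

\begin{lemma}\label{lem:hadamard}
We have $\EE\,\Gamma(u_1,\dots,u_k)\le\prod_{i=1}^k\EE\,\Gamma(u_i)$.
\end{lemma}

\begin{proof}
Let $P(s_1,\dots,s_k)$ be the polynomial (\ref{eq:gram}), and $P_k=\partial P/\partial s_k$.
We have $P\ge1$ on the nonnegative orthant.
By Proposition \ref{prop:rayleigh}, on this orthant $P_k/P$ is a non-increasing function of each of $s_1,\dots,s_{k-1}$.
Hence, for $s\ge0$,
$$P_k(s,\dots,s,0)\le\EE\,\Gamma(u_k)\cdot P(s,\dots,s,0).$$
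Dividing by $s^{k-1}$ and letting $s\to\infty$, we get
$$\EE\,\Gamma(u_1,\dots,u_k)\le\EE\,\Gamma(u_k)\cdot\EE\,\Gamma(u_1,\dots,u_{k-1}).$$
The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forests} and Corollary \ref{cor:43}]
Let $J=\{e_1,\dots,e_k\}$, with $e_i=a_ib_i$, and set $u_i=\mathbf 1_{a_i}-\mathbf 1_{b_i}$.
The vectors $u_i^F$ are the signed incidence vectors of the edges of $J$, in the graph obtained by contracting each tree of $F$ to a vertex.

Their Gram determinant is zero, unless $J\cap F=\emptyset$ and $F\cup J$ is a forest.
In that case it is a product over the trees $K$ of $F\cup J$.
The incidence matrix of a tree with $m$ edges has $m+1$ maximal minors, all equal to $\pm1$.
Hence, by the Cauchy--Binet formula, the factor corresponding to $K$ is $1+|J\cap K|$.

The mapping $F\mapsto F\cup J$ is a bijection from these forests $F$ onto the forests containing $J$, and it multiplies weights by $w^J$. Therefore
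$$w^J\,\EE\,\Gamma(u_1,\dots,u_k)=\EE\Bigl[\mathbf 1_{J\subseteq F}\prod_K\bigl(1+|J\cap K|\bigr)\Bigr].$$
For a single edge this gives $w_{e_i}\EE\,\Gamma(u_i)=2\,\PP(e_i\in F)$.
The first inequality of the theorem now follows from Lemma \ref{lem:hadamard}.

When $J\subseteq F$, the product over $K$ is at least $k+1$, and it is equal to $2^k$ if the edges of $J$ lie in different trees.
The two other inequalities follow. Corollary \ref{cor:43} is the case $k=2$.
\end{proof}

For Theorem \ref{thm:twosided}, we use Proposition \ref{prop:rayleigh} with a non zero matrix $S_0$.

Let $e=ab$, $f=cd$, and $H=G\setminus\{e,f\}$. The edges $e$ and $f$ may have common ends.
The forests of $H$ in which $a$ and $b$ are in different trees fall into the four types of Table 2.
There, $K_a$ denotes the tree containing $a$, and
$$u=\mathbf 1_a-\mathbf 1_b,\qquad v=\mathbf 1_c-\mathbf 1_d,\qquad z=\mathbf 1_c+\mathbf 1_d.$$

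$$
\begin{array}{|c|l||c|c|c|}
\hline
\text{type}&\text{position of $c$ and $d$}&\Gamma(u,v)&\Gamma(u,z)&\Gamma(u,v,z)\\ \hline\hline
1&\text{outside $K_a\cup K_b$, in two trees}&4&4&8\\ \hline
2&\text{exactly one in $K_a\cup K_b$}&3&3&4\\ \hline
3&\text{both in $K_a\cup K_b$}&0&4&0\\ \hline
4&\text{outside $K_a\cup K_b$, in one tree}&0&8&0\\ \hline
\end{array}
$$
\centerline{Table 2}

\medskip
For a random forest of $H$, let $p$ resp. $p'$ be the probability that $a,b$ resp. $c,d$ are in different trees.
Let $\theta$ and $\sigma$ be the probabilities of types 2 and 3.
Let $\mu$ be the probability of type 1 or 2, that is, the probability that adding both $e$ and $f$ gives a forest.
Set $D=\mu-pp'$.

\begin{lemma}\label{lem:quadratic}
For all real $\kappa,\lambda$, we have
$$(1-p')\,\theta\,\kappa^2-4(D+p'\sigma)\,\kappa\lambda+p'(\theta+4\sigma)\,\lambda^2\ge0.$$
\end{lemma}

\begin{proof}
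If $c,d$ are in different trees, then $\Gamma(v)=\Gamma(z)=2$ and $\Gamma(v,z)=4$.
Otherwise $\Gamma(v)=\Gamma(v,z)=0$ and $\Gamma(z)=4$.
If $a,b$ are in the same tree, every Gram determinant involving $u$ is zero.

Apply Proposition \ref{prop:rayleigh} to $H$, with $S_0=\tau zz^T$ and $\tau$ real.
By (\ref{eq:gram}) and Table 2, the four coefficients, divided by $\Psi_H(0)$, are
\begin{align*}
\alpha&=1+\tau(4-2p'),&\beta&=2p+\tau(8p-4\mu-\theta-4\sigma),\\
\gamma&=2p'+4p'\tau,&\delta&=4\mu-\theta+\tau(8\mu-4\theta).
\end{align*}
Set $\kappa=1+4\tau$ and $\lambda=1+2\tau$. Then
\begin{align*}
\alpha&=\kappa-2\tau p',&\beta&=2p\kappa-\tau(4\mu+\theta+4\sigma),\\
\gamma&=2p'\lambda,&\delta&=4\mu\lambda-\theta\kappa,
\end{align*}
and therefore
$$\beta\gamma-\alpha\delta=-4D\kappa\lambda-8p'\sigma\lambda\tau+\theta\bigl(\kappa^2-2\tau p'(\kappa+\lambda)\bigr).$$
Since $2\tau=\kappa-\lambda$, this is the quadratic form of the statement.
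It is thus nonnegative on the line $2\lambda-\kappa=1$, hence everywhere, by homogeneity and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twosided}]
Taking $\kappa=\lambda=1$ in Lemma \ref{lem:quadratic}, we get $D\le\theta/4$.
The discriminant of the same form gives
$$(D+p'\sigma)^2\le\tfrac14p'(1-p')\,\theta\,(\theta+4\sigma)\le\tfrac1{16}\theta^2+p'\sigma\theta.$$
Hence
$$-D\le p'\sigma+\sqrt{p'\sigma\theta}+\tfrac14\theta=\Bigl(\sqrt{p'\sigma}+\tfrac12\sqrt\theta\Bigr)^2.$$

We return to $G$. Set $W=1+w_ep+w_fp'+w_ew_f\mu$. We have
$$P_{00}=\frac1W,\quad P_{10}=\frac{w_ep}W,\quad P_{01}=\frac{w_fp'}W,\quad P_{11}=\frac{w_ew_f\mu}W,$$
$$\PP(\mathcal C_0)=\frac{w_e\sigma}W,\qquad\PP(\mathcal C_1)=\frac{w_ew_f\theta}W,\qquad\Cov(e,f)=\frac{w_ew_fD}{W^2}.$$
The upper bound on $D$ becomes $\Cov(e,f)\le\frac14P_{00}\PP(\mathcal C_1)$.
The lower bound, together with the Cauchy--Schwarz inequality, gives
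\begin{align*}
-\Cov(e,f)&\le\Bigl(\sqrt{P_{01}\PP(\mathcal C_0)}+\tfrac12\sqrt{P_{00}\PP(\mathcal C_1)}\Bigr)^2\\
&\le(P_{01}+P_{00})\bigl(\PP(\mathcal C_0)+\tfrac14\PP(\mathcal C_1)\bigr).
\end{align*}
The theorem follows, since $P_{01}+P_{00}\le1$.
\end{proof}

\section{Derivatives and Positive Correlation}

Let $N$ be a matroid on $E$. For $A\subseteq E$, the rank function of the free coextension of $N$ by $e$ is given by
$$r(A)=r_N(A)+\min\bigl(1,nl_N(A)\bigr),\qquad r(A\cup\{e\})=r_N(A)+1.$$
The element $f$ being free in $N^+$, adding it to a set lowers the corank by $1$ if the corank is positive, and raises the nullity by $1$ otherwise.

Suppose that $A$ has corank $i$ and nullity $j$ in $N$.
Table 3 gives the pair (corank, nullity) in $N^+$ of the four sets whose intersection with $E$ is $A$.

$$
\begin{array}{|l||c|c|c|c|}
\hline
&A&A\cup\{e\}&A\cup\{f\}&A\cup\{e,f\}\\ \hline\hline
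i=0,\ j=0&(1,0)&(0,0)&(0,0)&(0,1)\\ \hline
i>0,\ j=0&(i+1,0)&(i,0)&(i,0)&(i-1,0)\\ \hline
i=0,\ j>0&(0,j-1)&(0,j)&(0,j)&(0,j+1)\\ \hline
i>0,\ j>0&(i,j-1)&(i,j)&(i-1,j-1)&(i-1,j)\\ \hline
\end{array}
$$
\centerline{Table 3}

\medskip
\begin{proof}[Proof of Theorem \ref{thm:ratio}]
The bases of $N^+$ correspond to the entries $(0,0)$ of Table 3.
In the four columns they occur respectively for $(i,j)=(0,1)$, for $(0,0)$, for $(0,0)$ and $(1,1)$, and for $(1,0)$.
This gives the second column of Table 1, hence the first formula. The second formula follows from (\ref{eq:tpq}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:87}]
Set $b=\binom{2s}s$ and $\omega=s/(s+1)$.
For $U_{s,2s}$ we have $t_{00}=b$, $t_{10}=t_{01}=\omega b$ and $t_{11}=0$.
Hence for $N$ we have $t_{00}=b^2$, $t_{10}=t_{01}=2\omega b^2$ and $t_{11}=2\omega^2b^2$. By Theorem \ref{thm:ratio},
$$\rho(e,f)=\frac{4\omega^2}{1+2\omega^2}=\frac{4s^2}{3s^2+2s+1},$$
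which tends to $4/3$.

Uniform matroids are representable over every infinite field. This property is preserved by direct sum, by duality, and by free extension (add a generic vector).
Hence it holds for $N^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:allq}]
Let $Z_{00},Z_{10},Z_{01},Z_{11}$ be the sums of the weights of the sets in the four columns of Table 3.
For an arbitrary matroid $N$, write
$$T=t(N;x,y),\quad T'=t(N;x,1),\quad T''=t(N;1,y),\quad b=t(N;1,1).$$
From Table 3 we get $Z_{10}=T$ and
\begin{align*}
(y-1)Z_{00}&=T-(1-q)T',\\
(x-1)Z_{11}&=T-(1-q)T'',\\
qZ_{01}&=T-(1-q)(T'+T''-b).
\end{align*}
Hence we have the polynomial identity
$$q\,(Z_{11}Z_{00}-Z_{10}Z_{01})=(1-q)\bigl((1-q)T'T''-Tb\bigr).$$

Now let $N$ be the direct sum of $k$ copies of $U_{1,2}$, and set $m=2(x+y)$.
Then $Tb=m^k$, and $T'T''=(1+x)^k(1+y)^k=(m+q)^k$.
For $0<q<1$ we have $(m+q)^k\ge m^k+kqm^{k-1}$, and therefore
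$$Z_{11}Z_{00}-Z_{10}Z_{01}\ge(1-q)\,m^{k-1}\bigl((1-q)k-m\bigr).$$
By continuity, this inequality also holds for $q=0$. Its right side is positive by the choice of $k$.
\end{proof}

\medskip
We conclude by showing that $4/3$ is the exact limit of the construction, when all bases of $N$ are alike.

For a basis $B$ of $N$, let $C^*_i$ be the fundamental cocircuit of $i\in B$, and $C_j$ be the fundamental circuit of $j\notin B$. Set
$$\bar\iota(B)=\sum_{i\in B}\frac1{|C^*_i|},\qquad\bar\epsilon(B)=\sum_{j\notin B}\frac1{|C_j|}.$$
These are the activities of $B$ averaged over all orderings of $E$, an averaging also used in \cite{BCCP24}.

\begin{proposition}\label{prop:transitive}
Suppose that $\bar\iota(B)$ and $\bar\epsilon(B)$ do not depend on the basis $B$ of $N$,
as happens when the automorphism group of $N$ is transitive on bases.
Then $\rho(e,f)\le4/3$ for a uniform random basis of $N^+$.
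\end{proposition}

\begin{proof}
Average (\ref{eq:tpq}) over all orderings. We get $t_{10}=t_{00}\bar\iota$ and $t_{01}=t_{00}\bar\epsilon$.

Let $i\in B$ and $j\notin B$.
If $i\notin C_j$, then $C^*_i$ and $C_j$ are disjoint, and $i,j$ are both active with probability $1/(|C_i^*||C_j|)$.
If $i\in C_j$, or equivalently $j\in C_i^*$, they are never both active. Hence
$$t_{11}=\sum_B\Bigl(\bar\iota\,\bar\epsilon-\sum_{i\in B,\ j\notin B,\ i\in C_j}\frac1{|C^*_i||C_j|}\Bigr).$$
In the inner sum, each $i$ occurs fewer than $|C_i^*|$ times, and each $j$ fewer than $|C_j|$ times.
By the Cauchy--Schwarz inequality, this sum is at most $h=\sqrt{\bar\iota\,\bar\epsilon}$.
Therefore $t_{11}\ge t_{00}(h^2-h)$, and by Theorem \ref{thm:ratio}
$$\rho(e,f)\le\frac{h^2}{1-h+h^2}=\frac43-\frac{(h-2)^2}{3(1-h+h^2)}.\qedhere$$
\end{proof}

\begin{remark}
{\rm By Theorem \ref{thm:ratio} and the bound $\rho\le2$ of \cite{HSW22}, the activities of a uniform random basis of any matroid satisfy
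$\EE\,\iota\cdot\EE\,\epsilon\le2\bigl(1+\EE(\iota\epsilon)\bigr)$.
By Corollary \ref{cor:87}, the constant cannot be lowered below $4/3$.
We do not know whether $4/3$ is valid here for all matroids, nor, more generally, whether all matroids are $4/3$-Rayleigh.}
\end{remark}

\end{document}
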